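\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calY}{\mathcal Y}
\newcommand{\bdd}{\partial}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Generating the Goeritz groups of non-Haken $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scharlemann showed that eyeglass twists, together with the elementary motions of stabilizing bubbles, generate the Goeritz group of each Heegaard splitting of $S^3$. We show that in any closed orientable irreducible non-Haken $3$-manifold the same moves generate the Goeritz group of every Heegaard splitting, with finitely many exceptions.
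\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Heegaard splitting $M=A\cup_TB$ of a closed orientable $3$-manifold has a mapping class group $\Mod(M,T)$, made up of the isotopy classes of orientation preserving diffeomorphisms of $(M,A)$. The {\em Goeritz group} $G(M,T)$ is the kernel of the map to the orientation preserving mapping class group $\Mod(M)$; see \cite{JM}. Thus a Goeritz element records what happens to $T$ when it travels through $M$ and comes back.

Powell \cite{Po} proposed a finite generating set when $M=S^3$. Freedman and Scharlemann \cite{FS1} confirmed it in genus three. Scharlemann \cite{Sc1} then proved that in every genus $G(S^3,T)$ is the {\em eyeglass group} $\calE$, generated by eyeglass twists and by moving, flipping and exchanging bubbles. A recent preprint of Iguchi \cite{Ig} presents a proof of Powell's conjecture itself; we make no use of it.

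The group $\calE$ is defined for every splitting of every manifold, but for other manifolds generators have been found only for special splittings. Examples are the reducible splittings of genus two \cite{CK} and single stabilizations of splittings of high distance \cite{Jo}. Iguchi has also shown finite generation for strongly irreducible splittings of atoroidal manifolds (see the introduction to \cite{Ig}). Here we extend Scharlemann's theorem from $S^3$ to all non-Haken manifolds.

\begin{thm}\label{thm:main}
Let $M$ be a closed orientable irreducible non-Haken $3$-manifold. Then $G(M,T)=\calE$ for all but finitely many isotopy classes of Heegaard splittings of $M$. More precisely, once the genus of $T$ is large enough there is an exact sequence
\[1\to\calE\to\Mod(M,T)\to\Mod(M)\to1.\]
\end{thm}

Some exceptions are unavoidable. The genus two splitting of the Poincar\'e sphere is strongly irreducible, so $\calE$ is trivial, yet its hyperelliptic involution is a Goeritz element. We do not estimate the genus at which the exceptions stop, and we make no claim about Haken manifolds.

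\bigskip

Li \cite{Li2} proved that a splitting of large genus of a non-Haken manifold is stabilized. The heart of this paper is the corresponding statement for {\em loops} of splittings: in large genus every Goeritz element is, modulo $\calE$, the stabilization of a Goeritz element of smaller genus. Two further facts then give Theorem \ref{thm:main}. Every Goeritz element enters $\calE$ after enough stabilizations (Proposition \ref{prop:stable}), and $G(M,T)/\calE$ is finitely generated (Proposition \ref{prop:fg}), so that ``enough'' is uniform.

To destabilize an element $\tau$ we follow the plan of \cite{FS1} and \cite{Sc1}: find a cycle of weak reductions that captures $\tau$, and turn weak reductions into bubbles coherently. The second task is done in Section \ref{sect:reduce}, by an induction built on \cite{CG} and \cite{FS2}. In $S^3$ the first task is done by level spheres, and we need a replacement for them. As in \cite{CGK}, min-max theory represents $\tau$ by a two-parameter family of surfaces whose area is linear in the genus (Section \ref{sect:area}). We simplify this family by surgery until every member has been compressed (Section \ref{sect:pinch}). The members that resist simplification are nearly normal. As in \cite{Li2} they approximate a measured lamination, and since $M$ is non-Haken the lamination supplies many ways to continue (Section \ref{sect:gain}). The compressions then label the parameter space in the manner of \cite{RS} and \cite{Ba}, and the cycle can be read from the labels.

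{\bf General Remarks:} We work in the smooth category. From now on $M$ is closed, orientable, irreducible and non-Haken. In view of \cite{Sc1} we assume $M\ne S^3$. By geometrization, $M$ is hyperbolic or Seifert fibered and $\pi_1(M)\neq1$. In particular no Heegaard surface lies in a ball, even after disks are removed from it.

\section{Bubbles and the eyeglass subgroup}\label{sect:bubbles}

A {\em reducing curve} is an essential curve in $T$ that bounds disks on both sides. The resulting sphere bounds a unique ball, called a {\em bubble}. As in \cite{Sc1}, $\calE\subset G(M,T)$ is generated by the following, and its elements are {\em eyeglass moves}.
\begin{enumerate}
\item A {\em bubble move} slides a bubble, perhaps rotating it, around a loop in the rest of $T$.
\item A {\em flip} turns a genus one bubble through the angle $\pi$.
\item An {\em exchange} swaps two disjoint genus one bubbles along an arc.
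\item An {\em eyeglass twist} is given by disjoint essential disks $a\subset A$ and $b\subset B$, the {\em lenses}, and an arc in $T$ joining them. On $T$ it is the product of Dehn twists $t_{\bdd a}t_{\bdd b}t_c^{-1}$, where $c$ is the band sum of $\bdd a$ and $\bdd b$.
\end{enumerate}
The subgroup $\calE$ is normal in $\Mod(M,T)$. Put $Q(T)=G(M,T)/\calE$, and let $\calO(T)$ be the set of $\calE$-orbits of genus one bubbles.

\begin{thm}[Scharlemann \cite{Sc1}]\label{thm:S3}
For every Heegaard splitting of $S^3$ the Goeritz group is $\calE$.
\end{thm}

\begin{lemma}\label{lemma:inbubble}
An element of $\Mod(M,T)$ supported in a bubble is an eyeglass move. Two genus one bubbles that are disjoint, or lie in a common bubble, are in the same $\calE$-orbit.
\end{lemma}

\begin{proof}
Let $r$ be the reducing curve. Cap off the bubble to get a splitting of $S^3$. By Theorem \ref{thm:S3} the induced element is a product of generators, and each can be taken to avoid the cap. By the Birman exact sequence, what remains is a product of twists about $r$, which are bubble moves, and pushes of the capping disk along loops. The fundamental group of the capped surface is generated by simple loops that bound disks in $A$ or $B$. Up to twists about $r$, the push along such a loop is an eyeglass twist whose second lens is bounded by $r$.

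For the second statement use an exchange, or use the first statement and the uniqueness of splittings of $S^3$ \cite{Wa1}.
\end{proof}

So a reducing curve $r$ has a class $[r]\in\calO(T)$, that of any genus one bubble inside its bubble. The bubbles of disjoint reducing curves are nested or disjoint, so disjoint reducing curves have the same class.

Suppose $T'$ and $T''$ are each obtained from $T$ by inserting $j$ genus one bubbles. There is a diffeomorphism $(M,T')\to(M,T'')$ that takes new bubbles to new bubbles and induces the identity class on $(M,T)$. It is unique up to bubble moves, flips and exchanges. Hence a diffeomorphism between splittings has a stabilization that is unique up to eyeglass moves, and eyeglass moves stabilize to eyeglass moves. For a single stabilization $T^+$ we get a homomorphism
\[s\colon Q(T)\to Q(T^+).\]
Its image is the stabilizer of the class of the new bubble in $\calO(T^+)$.

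\begin{prop}\label{prop:stable}
Each element of $Q(T)$ is killed by some iterate of $s$.
\end{prop}

\begin{proof}
We use the naturality theorem of Juh\'asz, Thurston and Zemke \cite[Section 2]{JTZ}. Consider Heegaard diagrams of $M$ minus a ball, with attaching curves taken up to isotopy. They are related by $\alpha$-equivalences, $\beta$-equivalences, (de)stabilizations and diffeomorphisms. A {\em strong Heegaard invariant} assigns a set to each diagram and a bijection to each move, subject to four axioms:
\begin{itemize}
\item It is functorial for each kind of move.
\item It respects the distinguished rectangles, in which two moves are made in either order.
\item A diffeomorphism isotopic to the identity on the surface acts trivially.
\item A simple handleswap acts trivially. This is a loop made of an $\alpha$-equivalence, a $\beta$-equivalence and a certain diffeomorphism supported in a genus two bubble.
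\end{itemize}
Their theorem says that a loop of moves between embedded diagrams then acts trivially, provided its diffeomorphisms are isotopic to the identity in the punctured manifold.

Assign to a diagram the set of diffeomorphisms from a stabilization of its splitting to a stabilization of $(M,T)$, modulo eyeglass moves and further stabilization. The $\alpha$- and $\beta$-equivalences do not change the splitting and act as the identity. The first three axioms follow from the uniqueness just noted, and the fourth from Lemma \ref{lemma:inbubble}.

Represent $\tau\in G(M,T)$ by a map that fixes a small ball centered on $T$. The unit tangent bundle of $T$ is $\pi_1$-surjective in the frame bundle of $M$. So after pushing the ball around $T$ we may assume that $\tau$ is isotopic to the identity rel the ball. Now $\tau$, followed by an $\alpha$- and a $\beta$-equivalence, is a loop as above. It fixes the class of the identity map, so some stabilization of $\tau$ is an eyeglass move.
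\end{proof}

\section{From weak reductions to bubbles}\label{sect:reduce}

A {\em system} $\omega=(\calA,\calB)$ is a finite set of disjoint properly embedded disks, $\calA$ in $A$ and $\calB$ in $B$, with an essential disk on each side. Surgery on all the disks turns $T$ into a surface $F_\omega$. It divides $M$ into $M_A$, obtained from $A$ by cutting along $\calA$ and adding $2$-handles along $\calB$, and the symmetrically defined $M_B$. The {\em complexity} $c(\omega)=c(F_\omega)$ is the sum of $2\genus-1$ over the components that are not spheres. Any essential compression lowers it.

\begin{prop}\label{prop:rho}
There is a $\Mod(M,T)$-equivariant function $\rho$ from systems to $\calO(T)$ such that
\begin{enumerate}
\item[(a)] $\rho(\omega)=[r]$ whenever $r$ is a reducing curve disjoint from $\omega$, and
\item[(b)] $\rho(\omega)=\rho(\omega')$ whenever $\omega\subset\omega'$.
\end{enumerate}
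\end{prop}

The function $\rho$ plays the role of the certificates in \cite{Sc1}. A set of disks in a Heegaard split manifold is {\em aligned} if each disk meets the splitting surface in at most one circle, and the annuli so cut off are vertical. In particular these annuli miss some complete set of meridian disks.

\begin{thm}[\cite{Sc2}, \cite{FS2}]\label{thm:haken}
Any set of disjoint properly embedded disks in a Heegaard split compact orientable $3$-manifold can be aligned by an isotopy. Two properly isotopic aligned sets of essential disks are related by a sequence of isotopies through aligned sets, eyeglass twists, and passes of a genus one bubble through a disk.
\end{thm}

Call a disk of $\omega$ {\em redundant} if it lies in the compression body generated by the other disks on its side. (Spheres in the inner boundary are always capped off.) Two systems are {\em slide equivalent} if they are related by adding and deleting redundant disks.

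The cocores of $\calB$, together with $F_\omega$, form a spine for a Heegaard splitting of each component of $M_A$. Any two spines of a compression body are related by edge slides. So by Theorem \ref{thm:haken} the cocores can be slid off any disk set in $M_A$. The same holds in $M_B$, and by general position the ends of the two sets of cocores never meet. Hence:

\medskip
\noindent(S) {\em Given disjoint disk sets $E\subset M_A$ and $E'\subset M_B$, we may replace $\omega$ by a slide equivalent system so that $E\subset A$ and $E'\subset B$, both disjoint from the system. If $E'=\emptyset$ then $\calA$ is unchanged.}

\begin{proof}[Proof of Proposition \ref{prop:rho}]
We induct on complexity.

\medskip
{\em Step 1: Complexity zero.} Ignore inessential disks. Call a planar component of $T-\omega$ {\em mixed} if it has boundary curves from both $\calA$ and $\calB$. A curve in it that separates the two kinds is a reducing curve; call it a {\em splitting curve}. If $c(\omega)=0$ there is a mixed component, because $T$ is connected. Let $\rho(\omega)$ be the class of a splitting curve $r$.

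Splitting curves in different components are disjoint. The pure mapping class group of one component is transitive on its splitting curves. This group is generated by twists about curves that enclose one or two boundary circles, and these can be chosen to miss $r$ unless they enclose one circle of each kind. In that case the twist is an eyeglass twist times boundary twists. So $\rho(\omega)$ is well defined.

Add a disk $a\subset A$ to $\omega$. If some mixed component is untouched, $\rho$ does not change. Otherwise $\bdd a$ cuts the mixed component $Y$ in two, and one half is mixed. Its splitting curve cuts off only $\calB$-circles from $Y$, so it is disjoint from a splitting curve of $Y$. This proves (b). For (a), add to $\omega$ two disks bounded by parallel copies of $r$, one on each side. Then $r$ is a splitting curve.

\medskip
Now let $n>0$ and suppose $\rho$ has been defined in complexity less than $n$.

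\medskip
{\em Step 2: Disks up to isotopy.} Let $C\subset B$ be the compression body generated by a nonempty set of essential disks, and put $Y=A\cup C$. Let $E\subset Y$ be a nonempty set of disks with essential boundaries, such that surgery on $\bdd Y$ along $E$ gives complexity less than $n$. Align $E$ with $T$, choose disks $\calB'$ that generate $C$ and miss $E$, and put
\[\rho(C,E)=\rho(E\cap A,\calB').\]
By outermost arc surgery, any two choices of $\calB'$ are joined by a chain of inclusions, so (b) shows that this choice is immaterial. The choice of alignment is immaterial by Theorem \ref{thm:haken}. Indeed an eyeglass twist does not change $\rho$, by equivariance. Before and after a bubble pass we may choose $\calB'$ to miss the boundary of the bubble, and then (a) applies. By (b), enlarging $E$ does not change $\rho(C,E)$.

\medskip
{\em Step 3: Compressing to one side.} Let $c(\omega)=n$, and suppose $F_\omega$ has a compressing disk $D\subset M_A$. Let $C$ be generated by $\calB$. Let $E$ consist of those disks of $\calA$, extended vertically through $C$, whose boundaries are essential in $\bdd Y$. Put
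\[\rho_A(\omega)=\rho(C,E\cup D).\]
Innermost circle and outermost arc surgery join any two choices of $D$ by a chain of successively disjoint ones, so $D$ is immaterial. Adding a redundant disk to $\calB$ does not change $(C,E)$. Adding one to $\calA$ at most enlarges $E$, and $D$ can be chosen to miss it. So $\rho_A$ is invariant under slide equivalence. If $D$ lies in $A$ and misses $\omega$, then $\rho_A(\omega)=\rho(\omega\cup D)$.

The function $\rho_A$ satisfies (a). For let $r$ bound $a\subset A$. If $r$ is essential in $F_\omega$, take $D=a$. If not, choose $D$ to miss $a$, so that $\rho_A(\omega)=\rho_A(\omega\cup a)$. Now use (S) to put $D$ into $A$ without changing $\calA\cup a$, and apply (a) in lower complexity.

Define $\rho_B$ symmetrically. Since $M$ is non-Haken, at least one of $\rho_A(\omega)$ and $\rho_B(\omega)$ is defined.

\medskip
{\em Step 4: When both are defined, they agree.} Suppose there are disjoint compressing disks $D\subset M_A$ and $D'\subset M_B$. After (S), both values equal $\rho(\omega\cup D\cup D')$.

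Suppose there are none. Compress $F_\omega$ maximally to each side. The two resulting surfaces cobound a region that is Heegaard split by $F_\omega$. Its boundary is incompressible to the outside by maximality. It is also incompressible to the inside, since an aligned compressing disk would give disjoint disks $D$ and $D'$ (compare \cite{CG}). So the boundary consists of spheres, and some disk set $E\subset M_A$ compresses $F_\omega$ to spheres. After (S), $\omega\cup E$ has complexity zero and so has a splitting curve $r$. By Step 3 both values equal $[r]$.

\medskip
{\em Step 5: Conclusion.} Let $\rho(\omega)$ be the common value. It is equivariant and satisfies (a). For (b) it suffices, by symmetry, to add one disk $a\subset A$. If complexity drops, take $D=a$. If $a$ is redundant, use slide invariance. Otherwise $\bdd a$ is essential in $T$ and bounds a disk in $F_\omega$ that contains a copy of an essential disk of $\calB$. Then $\omega\cup a$ has a splitting curve, and (a) applies to both systems.
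\end{proof}

\section{Sweep-outs of small area}\label{sect:area}

\subsection{A linear bound}

\begin{lemma}\label{lemma:metric}
If $\pi_1(M)$ is infinite, there are a metric on $M$ and a constant $C$ such that $\Area(\Gamma)\le -C\chi(\Gamma)$ for every closed embedded minimal surface $\Gamma$.
\end{lemma}

\begin{proof}
For hyperbolic $M$ this is Gauss--Bonnet. Otherwise $M$ is Seifert fibered, with nonzero Euler number, over a triangle orbifold $\mathbb B/\Lambda$. Here $\mathbb B$ is the plane of curvature $\kappa\in\{0,-1\}$. Give $M$ its locally homogeneous metric with short fibers, and hence small bundle curvature $b>0$. If $u$ is the vertical component of the unit normal to $\Gamma$, the Gauss equation reads
\[K=b^2-(4b^2-\kappa)u^2-\tfrac12|\mathrm{II}|^2.\]
We claim that for small $b$ the mean of $K$ is at most $-b^2$ on every $\Gamma$; this proves the lemma. If not, there are surfaces $\Gamma_j$, with $b_j\to0$, on which the mean of $u^2$ is at most $1/2$ and the means of $|\mathrm{II}|^2$ and of $K^-=\max(-K,0)$ tend to zero.

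Lift to the universal covers. These converge to $\mathbb B\times\R$, and the deck groups converge to $\Lambda\times\R$. Work in a large fixed box, and call a point bad if $\int|\mathrm{II}|^2>\epsilon$ over its intrinsic unit ball. A maximal $2$-separated set of bad points has $N\le\epsilon^{-1}\int|\mathrm{II}|^2$ members, where the integral is over a slightly larger box. Its $r$-neighborhood has area at most $\frac12r^2(2\pi N+\int K^-)$ by \cite{Har}. For fixed $\epsilon$ and $r$ this is a vanishing fraction of the area in the box.

Let $\epsilon\to0$ and $r\to\infty$ slowly, and choose points with $u^2\le3/4$ that are far from all bad points. By the curvature estimate of \cite{CS}, the surfaces based at these points subconverge to a complete totally geodesic surface $\Sigma\subset\mathbb B\times\R$. It is not horizontal, and by embeddedness it crosses none of its images under $\Lambda$.

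If $\kappa=0$ this is impossible, since $\Lambda$ contains a rotation of order at least three. If $\kappa=-1$ then $\Sigma$ is vertical, over a geodesic that crosses none of its images. This geodesic meets a side of some fundamental triangle. The rotation about each end of that side carries the far half-plane into the near one, strictly so unless it has order two. Hence the product of the two rotations has infinite order, a contradiction.
\end{proof}

\begin{prop}\label{prop:width}
There are a metric on $M$ and a constant $C$ with the following property. Suppose a smooth family of genus $g$ Heegaard embeddings, parameterized by a cube, has area at most $a$ over the boundary. Then it is homotopic rel boundary to a family with area at most $\max(a,Cg)+1$.
\end{prop}

\begin{proof}
Let $W$ be the infimum of the maximal area over the homotopy class, and suppose $W>a$. The Simon--Smith theorem with Ketover's genus bound \cite{Ke}, \cite{CGK} gives $W=\sum n_i\Area(\Gamma_i)$, for disjoint embedded minimal surfaces with $-\sum n_i\chi(\Gamma_i)\le2g$. If $\pi_1(M)$ is infinite, apply Lemma \ref{lemma:metric}.

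Otherwise use the round metric, which has no stable two-sided minimal surfaces. By Wang and Zhou \cite[Theorem B]{WZ} (see also \cite[Theorem 3.1]{KL}), $W$ is then the area of a two-sided embedded minimal surface of genus at most $g$, with multiplicity one. Its preimage in $S^3$ is connected and has area at most linear in its genus \cite{CW}.
\end{proof}

\subsection{Grids}

Fix smooth spheres in general position that cut $M$ into a regular cell complex. (For example, shrink and smooth the vertex links of a barycentric subdivision.) Give them product neighborhoods so thin that any choice of one or more parallel copies of each sphere also cuts out a regular cell complex, whose isotopy type depends only on the numbers of copies. A {\em grid} is a choice of one copy of each sphere.

\begin{lemma}\label{lemma:family}
There is a constant $C=C(M)$ such that for each splitting $T$ of genus $g$ and each $\tau\in G(M,T)$ there are
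\begin{itemize}
\item a smooth family of splittings $A_x\cup_{T_x}B_x$ over an annulus $P$, with monodromy $\tau$ around the core, and
\item a triangulation of $P$, with a grid for each vertex,
\end{itemize}
having the following properties. Here $X_\sigma$ is the complex cut out by the grids at the vertices of a simplex $\sigma$.
\begin{enumerate}
\item For $x\in\sigma$ the surface $T_x$ is transverse to $X_\sigma$. It meets the $1$-skeleton in at most $Cg$ points, and the $2$-skeleton in a graph of length at most $Cg$.
\item Some spanning arc of $P$ is a union of edges, and over its middle part the family is a compact path of embeddings of $T$ that does not depend on $\tau$.
\item If $x$ is a vertex of $\sigma$ on the lower boundary circle or the lower part of that arc, the spheres of $X_\sigma$ meet $A_x$ in disjoint disks. The same holds for $B_x$ at the upper end.
\end{enumerate}
\end{lemma}

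\begin{proof}
Choose grids at random, uniformly and independently. Call a neighborhood of a spine {\em slim} if its boundary has area at most one and, with probability at least $0.999$, the spheres of three grids meet it in disjoint disks. By Sard's theorem, thin enough neighborhoods of any compact family of spines are slim.

Fix spines for $A$ and $B$ and write their complement as $T\times(0,1)$. Take an isotopy from the identity to $\tau$. Continue it by edge slides within $A$ and $B$ that return the spines to their places, and then by an isotopy that makes the map level preserving \cite{Wa2}. Applied to the levels $T\times t$, $\epsilon\le t\le1-\epsilon$, this gives a square of surfaces. Its two vertical sides agree up to $\tau$, and its horizontal sides are slim if $\epsilon$ is small. Apply Proposition \ref{prop:width} first to a fixed middle part of the vertical sides, outside which the levels are slim, and then to the square. Glue the vertical sides.

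Triangulate $P$ finely, with all valences at most six. By the area and coarea formulas, the expected values of the two quantities in (1) are at most a constant times the area. By Sard's theorem and compactness, the probability that transversality fails somewhere over a given triangle tends to zero with the mesh. So for large $C$ and small mesh, each triangle violates (1) or (3) with probability below $1/100$. This event is independent of those for all but twelve other triangles. The Lov\'asz local lemma gives a choice with no violations.
\end{proof}

In (3) some disk of each grid is essential, since $A_x$ and $B_x$ are $\pi_1$-surjective.

We will twice use the following elementary fact. Color the vertices of a triangulated annulus so that those on one boundary circle are all red and none on the other is. Then some core curve crosses only edges with exactly one red end. Call it a {\em dividing curve}.

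\subsection{Finite generation}

\begin{prop}\label{prop:fg}
For every splitting of $M$ the group $Q(T)$ is finitely generated.
\end{prop}

\begin{proof}
We induct on the genus $g$. Given $\tau$, take the family of Lemma \ref{lemma:family}. Call a simplex $\sigma$ {\em compressed} if, for $x\in\sigma$, the boundary of some $3$-cell of $X_\sigma$ contains an essential curve of $T_x$. An innermost such curve bounds a disk in $A_x$ or $B_x$; label $\sigma$ with that disk. Where (3) applies, use a disk in $A_x$ at the lower end and in $B_x$ at the upper end. If $\sigma\subset\sigma'$ are both compressed, their labels are disjoint up to isotopy, since the boundary of a cell of $X_{\sigma'}$ can be pushed into that cell.

Suppose $\sigma$ is not compressed. No component of $T_x$ in a $3$-cell can have complement a union of disks. So one component $\Theta_\sigma$ of the graph $T_x\cap X_\sigma^2$ cuts $T_x$ into disks; label $\sigma$ with $\Theta_\sigma$. Then no $\sigma'\supset\sigma$ is compressed, and $\Theta_\sigma\subset\Theta_{\sigma'}$. The label of a compressed face of $\sigma$ is bounded by a cycle in $\Theta_\sigma$.

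Let $\calM$ be the set of isotopy classes of graphs in $T$ that arise in this way, from any embedding isotopic to the inclusion, at most three grids, and at most $Cg$ points on the $1$-skeleton. Each has finite stabilizer in $G(M,T)$. There are also only finitely many orbits. Indeed, up to isotopy there are finitely many possibilities for the co-oriented ribbon neighborhood of $\Theta_\sigma$ in $M$. Its exterior is irreducible, so it determines the embedding of the surface up to isotopy.

Form a graph $\calY$ with vertex set $(\calM/\calE)\sqcup\calO(T)$. Join $\Theta\in\calM$ to each of its subgraphs that lies in $\calM$. Also join it to $\rho(a,b)$ for each two-disk system $(a,b)$ whose boundary curves are isotopic to cycles in $\Theta$. The group $Q(T)$ acts on $\calY$ with finitely many orbits of edges. Each vertex stabilizer is finite or is the image of a stabilization map $s$, so by induction it is finitely generated. Therefore the stabilizer of each component of $\calY$ is finitely generated.

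In the barycentric subdivision of $P$, color red the vertices labeled by disks in $A_x$. An edge crossed by a dividing curve gives a vertex of $\calY$: either $\rho$ of its two disks, or the graph at its other end. By Proposition \ref{prop:rho}, successive edges give equal or adjacent vertices. Going once around, we see that $\tau$ preserves the component of $\calY$ in which they lie.

The dividing curve crosses the middle part of the spanning arc. There the labels have bounded length in a fixed compact family of metrics on $T$, so only finitely many can occur. Thus every $\tau$ preserves one of finitely many components, and $Q(T)$ is a finite union of finitely generated subgroups.
\end{proof}

\section{Disks that gain}\label{sect:gain}

In this section and the next, fix a regular cell decomposition $X$ of $M$. The {\em weight} $w(F)$ of a surface is the number of its points on the $1$-skeleton $X^1$. A {\em normal disk} in a $3$-cell has positive weight and meets each edge at most once.

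Let $\gamma$ be a simple closed curve in a surface, or in a leaf of a lamination. A {\em spanning disk} for $\gamma$ is an embedded disk $D\subset M$ with $\bdd D=\gamma$, transverse to the surface along $\gamma$. Its interior may meet the surface. It {\em gains} if $\gamma$ bounds no disk of weight at most $w(D)$ in the surface.

\subsection{Laminations}

A measured lamination has finitely many {\em components}. Each is a parallel family of closed leaves, or is minimal with no closed leaf \cite{MS}. Our laminations are made of normal disks, and Euler characteristic is the usual linear function of the normal coordinates. Throughout this subsection, every component has $\chi<0$.

Here is one source of gaining disks. Suppose the boundary of a disk $H$ consists of an arc in a leaf and a fiber of a product region $Y\times I$ in the complement of the lamination. Call $H$ a {\em monogon}. Take a tree in $Y$ that runs from this fiber, away from $H$, through many points of $X^1$. Join two copies of $H$ by the vertical band over the frontier of a neighborhood of the tree. The result is a spanning disk of weight $2w(H)$, whose boundary encloses two copies of the tree in a disk of the leaf. It gains if the tree is large. Call this {\em doubling} the monogon.

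\begin{lemma}\label{lemma:innermost}
If a curve in a leaf of $\mu$ has a gaining disk $D$, then there is a gaining disk of weight at most $2w(D)$ whose interior misses $\mu$.
\end{lemma}

\begin{proof}
Make $D$ transverse to $\mu$, so that $D\cap\mu$ is a measured lamination of $D$. If it has a component with no closed leaf, then by Euler characteristic that component has a complementary ideal monogon in $D$. An innermost one contains only closed leaves, and its cusp runs into a noncompact product region. Double it. So in any case there is a gaining disk of weight at most $2w(D)$ that meets $\mu$ only in circles. Rename as $D$ one of least weight among these.

For a circle $c\subset D\cap\mu$, let $D_c$ be the subdisk it bounds. By Reeb stability and compactness, the condition that $D_c$ gains is open and closed in $c$. So we may pass to an innermost gaining subdisk. Now each interior circle $c$ bounds a disk $E_c$ in its leaf with $w(E_c)\le w(D_c)$. These disks form finitely many parallel families, and none contains $\bdd D$.

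Take a parallel family of disks $E_c$ whose interiors miss $D$, and let $c$ be its outermost circle in $D$. Replace $D_c$ by a copy of $E_c$ pushed into the adjacent complementary region. This removes the family, and by minimality it does not change weights. Finitely many such steps lower the largest number of circles in any one $E_c$. So eventually no interior circle remains.
\end{proof}

The next lemma adapts an argument of Floyd and Oertel \cite{FO}. The point is that its bound does not depend on $\mu$.

\begin{lemma}\label{lemma:uniform}
There is $R_0=R_0(X)$ such that every nonempty $\mu$ has a gaining disk of weight at most $R_0$ whose interior misses $\mu$.
\end{lemma}

\begin{proof}
If not, Lemma \ref{lemma:innermost} gives laminations $\mu_j$, each with one component, that have no gaining disk of weight at most $j$. We may assume that one branched surface fully carries them all, and that its fibered neighborhood $N$ has horizontal boundary $\bdd_hN\subset\mu_j$. Pass to a subsequence along which each component of the $I$-bundle $N-\mu_j$ is either constant or has weight tending to infinity. Split $N$ along the constant ones.

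Now the exterior of $N$ contains no monogon, for its double would gain when $j$ is large. Furthermore:

\medskip
\noindent$(*)$ {\em A curve in $\bdd_hN$ that has a spanning disk bounds a disk in $\bdd_hN$.}
\medskip

\noindent Indeed, for large $j$ the curve bounds a disk of bounded weight in a leaf of $\mu_j$. That disk is too light to contain a horizontal side of a component of $N-\mu_j$.

The exterior of $N$ is irreducible unless $N$ lies in a ball, in which case we regard $N$ as lying in $S^3$. By rational approximation, $N$ fully carries a closed two-sided surface $F\supset\bdd_hN$ with $\chi(F)<0$. The complement of $F$ is the union of the exterior of $N$ and an $I$-bundle, along vertical annuli. If one of these annuli compresses in the complement of $F$, then by $(*)$ it cuts off a component $D^2\times I$ of the exterior. Add all such components to the $I$-bundle. The remaining annuli are incompressible.

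The ambient manifold is non-Haken, so $F$ has a compressing disk. Choose one that meets the annuli minimally; it then meets them only in spanning arcs. An outermost arc would cut off a monogon, which cannot lie in the $I$-bundle and does not exist outside it. So the disk misses the annuli. It cannot lie in the $I$-bundle, and in the exterior of $N$ it contradicts $(*)$.
\end{proof}

Put $R=2R_0$.

\subsection{Nearly normal surfaces}

Let $S$ be a closed connected surface of genus $g$, transverse to $X$. Let $S^\circ$ be the union of those components of its intersections with $3$-cells that are normal disks. Call $S$ {\em $d$-normal} if all but $d$ points of $S\cap X^1$ are interior to $S^\circ$, and $|\chi(S)-\chi(S^\circ)|\le d$.

The {\em size} of a union $Z$ of normal disks is the genus of its regular neighborhood in $S$, plus the number of points of $X^1$ on its frontier. The size of $Z\cup Z'$ is at most a constant times the sum of the sizes.

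\begin{defin}\label{defin:site}
Fix an integer $m>R$. A {\em site} on $S$ is a pair $(N,D)$. Here $N$ is a union of normal disks, each component of which has weight at least $2m$, and $D$ is a spanning disk of weight at most $R$ for a curve in the interior of $N$. We require one of the following.
\begin{enumerate}
\item[(a)] In no closed surface containing $N$ does $\bdd D$ bound a disk of weight less than $2m$.
\item[(b)] A collar of $\bdd D$ in $D$ misses $X^1$ and contains $m$ parallel circles, $\bdd D$ among them, that bound disjoint disks in $N$, each of weight greater than $w(D)$.
\end{enumerate}
A {\em shadow} of the site is a union of normal disks that contains $N$ and $D\cap S^\circ$.
\end{defin}

\begin{prop}\label{prop:sites}
Given $C$, $d$, $m$ and $\delta>0$ there is $\epsilon>0$ with the following property. Let $S$ be $d$-normal, with genus $g>1/\epsilon$ and $w(S)\le Cg$, and let $Z\subset S$ have size at most $\epsilon g$. Then there is a site $(N,D)$ with $N\cap Z=\emptyset$ that has a shadow of size at most $\delta g$.
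\end{prop}

\begin{proof}
Suppose not, and take counterexamples $(S_j,Z_j)$ with $g_j\to\infty$ and with $Z_j$ of size $o(g_j)$.

\medskip
{\em Step 1: The limit.} The normal disks of $S_j$ fall into a bounded number of blocks of consecutive parallel disks. Number the points of $S_j$ along each edge. Within a block, the $i$th point on one edge is joined to the $(\pm i+\mathrm{const})$th point on the next. Divide the numbers by $g_j$ and pass to a subsequence. The blocks converge to those of a measured lamination with $\chi=-2$.

Let $\mu$ be the union of its components with $\chi<0$. The disks of $S_j$ that correspond to the other components form a set with $o(g_j)$ frontier points and with $\chi\ge-o(g_j)$. As $S_j$ is connected, this set has size $o(g_j)$. After a normal isotopy we may assume that the disks of $S_j$ converge to the corresponding disks of the lamination.

Call a leaf {\em generic} if it is two-sided and avoids the ends of the blocks; all but countably many are. For large $j$, a path in a generic leaf can be followed in $S_j$ from any nearby sheet. Following a loop shifts the sheets by an integer, its {\em holonomy}, which depends only on the blocks traversed. Holonomy is additive and vanishes around each normal disk. So it vanishes on loops that are null-homologous in the leaf.

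\medskip
{\em Step 2: A curve without holonomy.} Let $D_0$ be the disk of Lemma \ref{lemma:uniform}. Extend it vertically into $\mu$ to a small depth $\eta$. The extension meets $\mu$ in circles $\gamma_t$, $0\le t\le\eta$, bounding subdisks $D_t$ of the same weight. If $\gamma_0$ bounds a disk in its leaf, the $\gamma_t$ bound parallel disks, of weight greater than $w(D_0)$. If not, then for small $\eta$ no $\gamma_t$ bounds a disk of weight less than $2m$. The $\gamma_t$ with $t>0$ have a common holonomy $h_j$.

\smallskip
{\em Case 1: $h_j=0$ for infinitely many $j$.} Pass to those $j$, and put $D^*=D_t$ for a generic $t$.

\smallskip
{\em Case 2: $h_j\ne0$ for large $j$.} Then no generic $\gamma_t$ bounds a compact subsurface of its leaf. Call the two sides of $D_\eta$ right and left.

{\em Claim:} In some generic leaf there is an arc from the right side of a circle $\gamma_a$ to the left side of a circle $\gamma_b$, whose interior misses $D_a\cup D_b$.

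If the leaves are closed then, $\eta$ being small, each meets $D_\eta$ only once. The circle is nonseparating, and we take $a=b$. Otherwise fix a generic $t$. Each component of the complement of $\gamma_t$ in its leaf is unbounded, hence dense in this component of $\mu$. So from each side of $\gamma_t$ there is an arc to a circle of smaller depth; stop at the first such circle. If one of the two arcs joins a right side to a left side, use it. If neither does, use their union. This proves the Claim.

Push $D_a$ to the right and $D_b$ to the left, and band them together along the arc. The result is a spanning disk $D^*$ of weight at most $R$. The curves $\bdd D^*$, $\gamma_a$ and $\gamma_b$ cobound a pair of pants. Orient it using a co-orientation. Reversing the co-orientation reverses both the boundary orientation and the numbering of sheets, so the holonomy of a boundary circle $\gamma_t$ depends only on whether the pants lie to its right or left. Thus $\gamma_a$ and $\gamma_b$ contribute $h_j$ with opposite signs, and $\bdd D^*$ has no holonomy.

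If $\bdd D^*$ bounds a disk in the leaf, that disk is an annulus between $\gamma_a$ and $\gamma_b$, slit along the arc. As $\eta\to0$ the weight of such an annulus tends to infinity. For otherwise one combinatorial type occurs with $a,b\to0$; this forces $a=b$, and $\mu$ has a torus leaf. So we may assume that $\bdd D^*$ bounds no disk of weight less than $2m$.

\medskip
{\em Step 3: The sites.} In either case the sheets of $S_j$ near $\bdd D^*$ contain closed parallel copies of it, filling out a transverse interval $J$ of positive measure. Each copy has a spanning disk close to $D^*$ and of the same weight.

If $\gamma_0$ bounds a disk in its leaf, any $m$ of these copies give a site of type (b). Otherwise any one copy gives a site of type (a), since a light disk bounded by it would project onto a light disk in the leaf. In both cases $N$ consists of the normal disks within a large fixed distance of the chosen circles.

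The spanning disks meet only the following disks of $S_j$: those in the set of size $o(g_j)$ from Step 1, those of depth at most $\eta$ along $\gamma_0$, those near the band, and $o(g_j)$ others. So if $\eta$ and $J$ are small, every one of these sites has a shadow of size at most $\delta g_j$.

\medskip
{\em Step 4: Avoiding $Z_j$.} By assumption every such site meets $Z_j$. So all but at most $m$ of the copies lie within a bounded distance of $Z_j$. Let $\lambda$ be the union of the leaves through $J$. It is a minimal component of $\mu$ or a subfamily of closed leaves, so $\chi(\lambda)<0$. Apart from a set of arbitrarily small measure, $\lambda$ lies within a bounded leafwise distance of $J$. Since $Z_j$ has only $o(g_j)$ frontier points, it must contain all but $o(g_j)$ of the disks that correspond to $\lambda$. Its genus is then at least $\frac12|\chi(\lambda)|g_j-o(g_j)$, a contradiction.
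\end{proof}

\section{Pinching a family}\label{sect:pinch}

We begin with a smooth family of genus $g$ Heegaard surfaces over a compact surface $P$, and modify it by surgery. The modified surfaces $S_x$ may be disconnected, and they may have {\em nodes}, which are conical points at which a neck has been shrunk.

\subsection{The operation}

Let $D$ be a disk in $M$, with a product neighborhood in which $X^1$ is vertical. It may move with $x$ by an isotopy that preserves $X^1$. Let $V'\subset V\subset P$, with $V'$ compact and $V$ open. We use Hatcher's device of parallel copies \cite{Ha}. By Sard's theorem, $V'$ is covered by small open disks $U_i\subset V$, no four of which overlap, for which there are distinct parallel copies $D_i$ of $D$ with this property: for $x\in\overline{U_i}$, the surface $S_x$ is transverse to $D_i$ and to $\bdd D_i$, has no node on $D_i$, and misses $D_i\cap X^1$.

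Order the circles of $S_x\cap D_i$, innermost first. Working in a thin slab around $D_i$, shrink each circle in turn across the subdisk it bounds, passing each point of $X^1$ once, and then cut the resulting node. Run this process up to a stage that depends on $x$: not at all near $\bdd U_i$, and to completion over compact subsets of the $U_i$ that still cover $V'$. Call this {\em pinching along $D$}. A sphere with a base point may replace $D$; each circle is then shrunk across the side that misses the base point. A {\em pinching} is a finite sequence of these operations, perhaps stopped at a time that depends on $x$.

We keep the family in general position. So each parameter has a neighborhood, called a {\em chart}, over which the surfaces vary by an isotopy that preserves $X$, except in at most two small {\em exceptional balls}. These contain the nodes and the tangencies with $X$, and in them the family has one of finitely many local forms. A parameter with no node or tangency is {\em generic}.

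Call $x$ {\em live} if, once its nodes are smoothed, $S_x$ has a component of genus $g$. This is the {\em main surface} $T_x$. The other components are spheres, which we carry along but do not count. The {\em cost} of a generic live parameter is $w(T_x)$.

At a live parameter, pinching along $D$ changes $T_x$ in two ways. It replaces certain disks $E\subset T_x$ by copies of the subdisks of $D$ with the same boundaries. It also leaves at most three circles partly shrunk, and these add at most $6w(D)$ to the cost. By irreducibility each replacement is realized by an ambient isotopy. So the compressing disks of $T_x$, with their sides, are identified with those of the original surface.

\begin{lemma}\label{lemma:labels}
Suppose that after some pinching no parameter is live. Then each vertex $x$ of a sufficiently fine triangulation of $P$ can be labeled by a compressing disk of the original surface, so that adjacent vertices have disjoint labels. The label at $x$ is the first essential disk along which the surface was cut.
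\end{lemma}

\begin{proof}
For each circle shrunk during the pinching, consider the set of $x$ for which this circle is an essential node at some time when $x$ is live. These finitely many closed sets cover $P$, and on each the corresponding disk is locally constant. An essential node cannot be cut while $x$ remains live. So if $x$ lies in two of the sets, the two nodes are present at the same time and the disks are disjoint. Choose the mesh so small that any two of the sets which meet a common edge also meet each other nearby.
\end{proof}

\subsection{Making the surfaces nearly normal}

\begin{lemma}\label{lemma:normalize}
Given $m$ there is $d=d(X,m)$ with the following property. Any family can be pinched, without ever raising a cost, so that at each generic live parameter either the cost has fallen by at least $m$ or the main surface is $d$-normal.
\end{lemma}

\begin{proof}
We pinch only along surfaces of weight zero, so no cost rises. Consider a generic live parameter at which the total loss of cost is less than $m$. ``Bounded'' will mean bounded in terms of $X$ and $m$. For a $3$-cell $\Delta$ and an edge $e\subset\bdd\Delta$ put
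\[u(\Delta,e)=\sum_c\left\lfloor\tfrac12|c\cap e|\right\rfloor,\]
where $c$ runs over the curves of $T_x\cap\bdd\Delta$. We treat the pairs $(\Delta,e)$ in turn, each by two operations over all of $P$.

Shorten $e$ slightly, losing a bounded number of points, and call its new ends $v_0$ and $v_1$. Take a collar $\bdd\Delta\times I\subset\Delta$. By general position and compactness, if the collar is thin then each $S_x$ meets it in spanning annuli that are transverse to the levels and miss $\{v_0,v_1\}\times I$, apart from a bounded number of components of bounded topology.

{\em First operation.} Pinch along the level spheres of the collar, with base point $v_1$. Let $H$ be the rectangle $e\times I$. The main surface now misses the inner side of $H$. Each of its spanning annuli has been capped off once. The cap misses $v_1\times I$, and it meets $v_0\times I$ just when $|c\cap e|$ is odd. So, up to a bounded error, at least $u(\Delta,e)$ arcs of $T_x\cap H$ have both ends on $e$.

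{\em Second operation.} Pinch along the disk made of two parallel copies of $H$, joined by a strip that runs around the far side of $e$. If the copies are close enough, all but a bounded number of the arcs just counted double to circles in this disk. These circles bound disjoint disks of weight two in $T_x$. So the cost falls by at least $2u(\Delta,e)$, up to a bounded error. Hence $u(\Delta,e)$ was bounded.

It stays bounded. A first operation only deletes curves from the boundaries of cells. The disk of a second operation meets the $2$-skeleton in a bounded number of arcs parallel to $e$. The circles of $T_x$ that cross these arcs are the doubles above, each of which loses weight, and a bounded number of others that pass through exceptional balls. So there are a bounded number of crossings, and we shrink the circles without creating more. The curves on the boundary of each cell thus undergo a bounded number of band moves, and a band move changes each $u$ by at most one.

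When all pairs have been treated, only a bounded number of points lie on curves that meet some edge twice. Finally pinch along level spheres in every cell. Afterwards $T_x$ meets the $3$-cells in disks, apart from a bounded number of pieces of bounded topology. A disk of weight zero is adjacent to one of these pieces. So $T_x$ is $d$-normal for a bounded $d$.
\end{proof}

\subsection{Lowering the cost}

The disk of a site may cross many sheets of the surface. The next lemma ensures that surgery on those sheets costs nothing.

\begin{lemma}\label{lemma:taut}
Let $L\subset M$ be closed. Suppose $D$ has least weight among the embedded disks that miss $L$ and agree with $D$ near $\bdd D$. Let $E$ be an embedded disk, transverse to $D$ and missing $L\cup\bdd D$, whose boundary bounds a subdisk $D_0\subset D$. Then $w(E)\ge w(D_0)$.
\end{lemma}

\begin{proof}
Induct on the number of circles of $E\cap D$. If $\bdd E$ is the only one, compare $D$ with $(D-D_0)\cup E$. Any other circle bounds disks $E_1\subset E$ and $D_1\subset D$, with $w(E_1)\ge w(D_1)$ by induction. If such a circle is innermost in $D$, replace $E_1$ by a copy of $D_1$ and use induction again. If none is, then $D_1\supset D_0$, and $w(E)\ge w(E_1)\ge w(D_1)\ge w(D_0)$.
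\end{proof}

\begin{prop}\label{prop:kill}
Given $X$ and $C$, the following holds for all sufficiently large $g$. Suppose the cost is at most $n\le Cg$ over an open set $V\subset P$, and let $V'\subset V$ be compact. Then there is a pinching, supported over $V$, after which no point of $V'$ is live and the cost over $V$ is at most $n+18R$.
\end{prop}

\begin{proof}
Work over a compact neighborhood of $V'$ in $V$. It suffices to lower the bound on cost from $n$ to $n-1$, without exceeding $n+18R$ along the way. For we can repeat this until no parameter is live, and then stop the whole process at a time that falls to zero outside $V'$.

Fix $m>18R$, also larger than the weight that can occur in the exceptional balls. Apply Lemma \ref{lemma:normalize}. Call a generic live parameter {\em high} if its cost now exceeds $n-m$. At a high parameter the main surface is $d$-normal.

Cover the parameter space by small open disks, called {\em tiles}, in three colors, so that tiles of one color are disjoint and each tile meets a bounded number of others. (Use a handle decomposition from a fine triangulation of bounded valence.) Give them compact cores that still cover. Call two tiles {\em near} if some tile meets both. We take the tiles so small that those near any one tile lie in a single chart, which we assign to it. Discard the tiles with no high parameter, and choose a high parameter in each of the others.

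\medskip
{\em Step 1: Choosing sites.} Within a chart, the normal disks that miss the exceptional balls can be carried from one parameter to another. The main surfaces at two high parameters of a chart share all but a bounded number of their normal disks. Indeed, away from the exceptional balls both lie in the main surface at a parameter where all the nodes of the chart are smoothed, and that has cost at most $n$.

Choose a site $(N,D)$ for each tile by Proposition \ref{prop:sites}, one color after another. We require $N$ to avoid, for every near tile,
\begin{itemize}
\item the exceptional balls of its chart, and the normal disks not shared with it, and
\item the shadow of its site, if it has an earlier color.
\end{itemize}
The constants are fixed in reverse order. Take $\delta_3=1$, and let $\epsilon_3$ be given by the proposition. Take $\delta_2$ so small that the set to be avoided by the third color has size at most $\epsilon_3g$, and let $\epsilon_2$ be given by the proposition. Choose $\delta_1\le\delta_2$ from $\epsilon_2$ in the same way. For large $g$ all the choices can be made.

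Carry each site over its tile by an isotopy that preserves $X$ and follows the normal disks. Its disk $D$ misses the union $L$ of the sets $N$ of the near tiles of later color. Replace $D$ by a disk of least weight that misses $L$ and agrees with $D$ near the boundary. For type (b), an isotopy near the old collar restores that collar without changing weight. So $(N,D)$ is still a site.

\medskip
{\em Step 2: Pinching.} One color after another, pinch along $D$ over each tile, to completion over its core. (Extend $D$ slightly, so that $\bdd D$ is one of the circles.) When the turn of a tile comes, neither its own $N$ nor that of any later tile which it meets has been touched. For the first color this holds for every near tile. Accordingly, for the second color we let $L$ in Step 1 include only the tiles that it meets.

Suppose this pinching replaces a disk $E\subset T_x$ by a subdisk $D_0\subset D$. We claim that $w(E)\ge w(D_0)$. If $E$ contains $\bdd D$, this follows from Definition \ref{defin:site}. If $E$ meets $L$, it contains a component of $L$, so $w(E)\ge2m>R$. Otherwise Lemma \ref{lemma:taut} applies.

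So replacements never raise the cost. Each color adds at most $6R$ through partly shrunk circles, and the cost never exceeds $n+18R$. A parameter that was not high ends with cost at most $n-m+18R<n$.

\medskip
{\em Step 3: The gain.} Let $x$ be a high parameter that remains live. It lies in the core of a tile, with site $(N,D)$. Since $x$ is high and the components of $N$ have weight at least $2m$, at the outset $N\subset T_x$. If an earlier color removes a component of $N$ from $T_x$, that one replacement lowers the cost by at least $2m-R>m$.

Otherwise $N\subset T_x$ when we pinch along $D$. All the circles of $T_x\cap D$ are inessential in $T_x$, since $x$ stays live, and the maximal disks they bound are replaced. For type (a), one of these disks has weight at least $2m$. For type (b), they contain $m$ disjoint disks, each heavier than $D$. Either way the replacements lower the cost by at least $m$. So the final cost is at most $n-m+18R<n$.
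\end{proof}

\section{Eyeglass moves generate}\label{sect:finale}

\begin{thm}\label{thm:destab}
There is $g_0=g_0(M)$ such that, if $T$ has genus $g>g_0$, every $\tau\in G(M,T)$ fixes an element of $\calO(T)$. In particular $T$ is stabilized.
\end{thm}

\begin{proof}
Take the family of Lemma \ref{lemma:family}. Only three isotopy types of complex $X_\sigma$ occur; let $R$ serve for all of them.

For each vertex $v$ on the lower boundary circle, choose an essential disk of $A_x$ in a face of $X_v$. By Lemma \ref{lemma:family}(3), the disks for adjacent vertices are disjoint and miss the $1$-skeleta in use there. Pinch along them over a neighborhood of the circle, and do the same with disks of $B_x$ at the upper circle. No cost changes, and now no boundary parameter is live.

Apply Proposition \ref{prop:kill} in three rounds.
\begin{enumerate}
\item In the interior of each triangle $\sigma$, use $X_\sigma$ to kill a neighborhood of the barycenter.
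\item The live parts of the arcs dual to the edges $\sigma$ now have disjoint neighborhoods. In each, use $X_\sigma$ to kill a smaller neighborhood.
\item What is still live is a compact subset of the open cells dual to the vertices. In the cell dual to $v$, use $X_v$ to kill it.
\end{enumerate}
Passing to a face of $\sigma$ only shrinks the $1$-skeleton of $X_\sigma$. So the relevant cost never exceeds $Cg+54R$, and the proposition applies once $g$ exceeds a constant that depends only on $M$.

No parameter is now live. Label the vertices of a fine triangulation by Lemma \ref{lemma:labels}, and color red those whose disk lies in $A_x$. All vertices of the lower circle are red, and none of the upper circle is. The edges crossed by a dividing curve give two-disk systems
\[(a_0,b_0),\ (a_1,b_1),\ \dots,\ (a_k,b_k)=\tau(a_0,b_0),\]
in which the union of any two successive terms is a system. By Proposition \ref{prop:rho}, $\tau$ fixes $\rho(a_0,b_0)$.
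\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:destab} and the description of the image of $s$ in Section \ref{sect:bubbles}, when $g>g_0$ each element of $Q(T)$ is the stabilization of an element of $Q(T')$, for some splitting $T'$ of genus $g-1$. Iterating, it lies in $s^{g-g_0}(Q(T_0))$ for some splitting $T_0$ of genus $g_0$.

A non-Haken manifold has only finitely many splittings of each genus, up to isotopy \cite{Li1}. So there are finitely many groups $Q(T_0)$, and by Proposition \ref{prop:fg} each is finitely generated. By Proposition \ref{prop:stable} a single iterate $s^k$ kills all their generators. Hence $Q(T)$ is trivial, that is $G(M,T)=\calE$, whenever $g\ge g_0+k$. Only finitely many splittings have smaller genus.

Finally, every splitting of genus greater than $g_0$ is a stabilization of one of the finitely many $T_0$. By the Reidemeister--Singer theorem there is therefore just one isotopy class of splittings, with sides labeled, in each large genus. For such a splitting $\Mod(M,T)\to\Mod(M)$ is onto, and the exact sequence follows.
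\end{proof}

\begin{thebibliography}{CGK}

\bibitem[Ba]{Ba} D. Bachman, Topological index theory for surfaces in 3-manifolds, {\em Geom. Topol.} {\bf 14} (2010), 585--609.

\bibitem[CG]{CG} A. Casson and C. McA. Gordon, Reducing Heegaard splittings, {\em Topology Appl.} {\bf 27} (1987), 275--283.

\bibitem[CK]{CK} S. Cho and Y. Koda, The mapping class groups of reducible Heegaard splittings of genus two, arXiv:1702.05306.

\bibitem[CS]{CS} H. I. Choi and R. Schoen, The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature, {\em Invent. Math.} {\bf 81} (1985), 387--394.

\bibitem[CW]{CW} H. I. Choi and A.-N. Wang, A first eigenvalue estimate for minimal hypersurfaces, {\em J. Differential Geom.} {\bf 18} (1983), 559--562.

\bibitem[CGK]{CGK} T. Colding, D. Gabai and D. Ketover, On the classification of Heegaard splittings, {\em Duke Math. J.} {\bf 167} (2018), 2833--2856.

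\bibitem[FO]{FO} W. Floyd and U. Oertel, Incompressible surfaces via branched surfaces, {\em Topology} {\bf 23} (1984), 117--125.

\bibitem[FS1]{FS1} M. Freedman and M. Scharlemann, Powell moves and the Goeritz group, arXiv:1804.05909.

\bibitem[FS2]{FS2} M. Freedman and M. Scharlemann, Uniqueness in Haken's theorem, arXiv:2004.07385.

\bibitem[Har]{Har} P. Hartman, Geodesic parallel coordinates in the large, {\em Amer. J. Math.} {\bf 86} (1964), 705--727.

\bibitem[Ha]{Ha} A. Hatcher, Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds, {\em Topology} {\bf 15} (1976), 343--347.

\bibitem[Ig]{Ig} D. Iguchi, A proof of Powell's conjecture on the Goeritz group of $S^3$, arXiv:2605.21905.

\bibitem[Jo]{Jo} J. Johnson, Mapping class groups of once-stabilized Heegaard splittings, arXiv:1108.5302.

\bibitem[JM]{JM} J. Johnson and D. McCullough, The space of Heegaard splittings, {\em J. Reine Angew. Math.} {\bf 679} (2013), 155--179.

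\bibitem[JTZ]{JTZ} A. Juh\'asz, D. Thurston and I. Zemke, Naturality and mapping class groups in Heegaard Floer homology, {\em Mem. Amer. Math. Soc.} {\bf 273} (2021), no. 1338.

\bibitem[Ke]{Ke} D. Ketover, Genus bounds for min-max minimal surfaces, {\em J. Differential Geom.} {\bf 112} (2019), 555--590.

\bibitem[KL]{KL} D. Ketover and Y. Liokumovich, The Smale conjecture and min-max theory, arXiv:2310.05756.

\bibitem[Li1]{Li1} T. Li, Heegaard surfaces and measured laminations, I: the Waldhausen conjecture, {\em Invent. Math.} {\bf 167} (2007), 135--177.

\bibitem[Li2]{Li2} T. Li, Heegaard surfaces and measured laminations, II: non-Haken 3-manifolds, {\em J. Amer. Math. Soc.} {\bf 19} (2006), 625--657.

\bibitem[MS]{MS} J. Morgan and P. Shalen, Degenerations of hyperbolic structures, II: measured laminations in 3-manifolds, {\em Ann. of Math.} {\bf 127} (1988), 403--456.

\bibitem[Po]{Po} J. Powell, Homeomorphisms of $S^3$ leaving a Heegaard surface invariant, {\em Trans. Amer. Math. Soc.} {\bf 257} (1980), 193--216.

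\bibitem[RS]{RS} H. Rubinstein and M. Scharlemann, Comparing Heegaard splittings of non-Haken 3-manifolds, {\em Topology} {\bf 35} (1996), 1005--1026.

\bibitem[Sc1]{Sc1} M. Scharlemann, Generating the Goeritz group of $S^3$, arXiv:2011.10613.

\bibitem[Sc2]{Sc2} M. Scharlemann, A strong Haken theorem, {\em Algebr. Geom. Topol.} {\bf 24} (2024), 717--753.

\bibitem[Wa1]{Wa1} F. Waldhausen, Heegaard-Zerlegungen der 3-Sph\"are, {\em Topology} {\bf 7} (1968), 195--203.

\bibitem[Wa2]{Wa2} F. Waldhausen, On irreducible 3-manifolds which are sufficiently large, {\em Ann. of Math.} {\bf 87} (1968), 56--88.

\bibitem[WZ]{WZ} Z. Wang and X. Zhou, Existence of four minimal spheres in $S^3$ with a bumpy metric, arXiv:2305.08755.

\end{thebibliography}

\end{document}
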